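\documentclass[reqno]{amsart}

\usepackage{amsmath}
\usepackage{amssymb, latexsym}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\defect}{def}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{CM}{Converse to Mazur's Inequality in Families}
\newtheorem*{AT}{Approximation Theorem}
\newtheorem*{COR}{Corollary}
\newtheorem{fact}{Fact}

\numberwithin{equation}{section}

\begin{document}

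\title{A converse to Mazur's inequality \\
for families of crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{}
We determine which Hodge and Newton polygons occur in one-parameter families
of $F$-crystals, in every weight and for every unramified group.
Let $k$ be an algebraically closed field of characteristic $p>0$, let
$W=W(k)$, and write $\sigma$ for the Frobenius on the Witt vectors of any
perfect ring. Let $G$ be a connected reductive group over $\mathbb Z_p$ with
Lie algebra $\g$, and put $K=G(W)$. Roots and coweights are the absolute ones,
for a Borel pair defined over $\mathbb Z_p$.

Let $B(G)$ be the set of $\sigma$-conjugacy classes in $G(W[1/p])$; it does not
depend on $k$. A class $c$ has a dominant Newton point $\nu_c$. We write
$c_0\leq c$ if the two classes have the same Kottwitz invariant and
$\nu_c-\nu_{c_0}$ is a nonnegative combination of simple coroots
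(cf.~\cite{RR96}). For a dominant coweight $\mu$, put
$B(G,\mu)=\{c: c\leq[\mu(p)]\}$. The Newton point of $\mu(p)$ is the Galois
average $\mu^\diamond$ of $\mu$.

Let $X=\Spec R$ be a smooth connected affine curve over $k$, or
$\Spec k[[t]]$. Choose a flat $p$-adically complete lift $\cR$ of $R$ over $W$
and a Frobenius lift $\varphi$. A \emph{$G$-crystal} on $X$ is a $G$-torsor
$\mathcal E$ over $\cR$ with a topologically quasi-nilpotent connection and a
horizontal isomorphism $\varphi^*\mathcal E[1/p]\cong\mathcal E[1/p]$. Its fiber
at a point with values in an algebraically closed field $k'$ is an element of
$G(W(k')[1/p])$, up to $\sigma$-conjugation by $G(W(k'))$. The $G$-crystal has
\emph{Hodge type} $\mu$ if every such fiber lies in
$G(W(k'))\mu(p)G(W(k'))$. Here is our main result.

\begin{CM}
Let $\mu$ be dominant and let $c_0,c\in B(G)$. There is a $G$-crystal of Hodge
type $\mu$ over $k[[t]]$ with special class $c_0$ and generic class $c$ if and
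only if
\begin{itemize}
\item[(i)] $c\in B(G,\mu)$,
\item[(ii)] $c_0\leq c$, and
\item[(iii)] $\nu_c-\nu_{c_0}$ is a linear combination of the simple coroots
$\alpha^\vee$ for which $\langle\alpha,\nu_c\rangle\leq1$.
\end{itemize}
When these conditions hold, any element of $c_0\cap K\mu(p)K$ can be prescribed
as the special fiber, and the $G$-crystal can be chosen to come from a smooth
algebraic curve.
\end{CM}

We call (iii) the \emph{gap condition}. For $GL_n$ it says that the special
Newton polygon passes through every vertex of the generic one at which the slope
changes by more than $1$. For example, every isoclinic $F$-crystal with Hodge
slopes $(3,3,3,0,0,0)$ deforms, with constant Hodge polygon, to one with Newton
slopes $(\frac52,\frac52,\frac32,\frac32,\frac12,\frac12)$, while none deforms
to one with Newton slopes $(\frac73,\frac73,\frac73,\frac23,\frac23,\frac23)$.
Our method also allows several fibers to be prescribed.

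\begin{COR}
The following are equivalent.
\begin{itemize}
\item[(a)] $\langle\alpha,\mu^\diamond\rangle\leq1$ for all simple roots $\alpha$.
\item[(b)] Any finitely many elements of $K\mu(p)K$ are fibers of a single
$G$-crystal of Hodge type $\mu$ on an open subset of the affine line.
\item[(c)] Some $G$-crystal of Hodge type $\mu$ on a smooth connected curve has
fibers in every class of $B(G,\mu)$.
\end{itemize}
\end{COR}

The necessity of the three conditions is known. Condition (i) is Mazur's
inequality and (ii) is Grothendieck's specialization theorem
\cite{Kat79,RR96}. Condition (iii) comes from the theorem of Drinfeld and
Kedlaya on gaps between generic slopes \cite{Ked00,DK17}. What is new is that
there is no further obstruction.

Over a point, the converse to (i) is due to Kottwitz and Rapoport \cite{KR03}
for $GL_n$ and $GSp_{2n}$, to Leigh \cite{Lei04} for split classical groups, to
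Wintenberger \cite{Win05} for minuscule $\mu$, and to Gashi \cite{Gas10} in
general. For $p$-divisible groups the gap condition is empty, and the theorem is
the conjecture in Grothendieck's letter to Barsotti \cite{Gro74}. That conjecture
was proved by Oort \cite{Oor00,Oor01} and extended to data of Hodge type by
Hamacher \cite{Ham17}. Viehmann \cite{Vie13} proved the analogue for split loop
groups and arbitrary $\mu$; there the families carry no connection, and (iii)
does not appear. Some hypergeometric families of higher weight are worked out in
\cite[App.~A]{DK17}.

The difficulty in higher weight is the connection. Families without one are
plentiful, so we will approximate them by $G$-crystals. Let $X=\Spec R$ be a
smooth connected affine curve and $\Sigma$ a nonempty finite set of closed
points. To \emph{shrink} $X$ is to replace it by an affine open neighborhood of
$\Sigma$. A \emph{perfect family} on $X$ is an element
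$A\in G(W(R^{\perf})[1/p])$. A $G$-crystal with trivial torsor on the curve
$\Spec R^{1/p^m}$ gives a perfect family, namely the matrix of its Frobenius
over $W(R^{\perf})$ in some trivialization. We call $A$ \emph{approximable} if,
for every $N$, after shrinking $X$ there is a family $B$ of this kind with
$BA^{-1}\equiv1 \bmod p^N$.

\begin{AT}
A perfect family is approximable if and only if, for each $z\in\Sigma$, its
class at $z$ and its generic class satisfy the gap condition.
\end{AT}

The isocrystals so obtained are convergent. We do not claim that they are
overconvergent or of geometric origin, and we do not treat bases of higher
dimension.

Two standard facts will be used.

\begin{fact}\label{open}
Let $k'$ be algebraically closed and $b\in G(W(k')[1/p])$. Every element
sufficiently close to $b$ is $\sigma$-conjugate to $b$ under $G(W(k'))$.
\end{fact}

\begin{fact}\label{dense}
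Embed $\cR$ in $W(R^{\perf})$ compatibly with Frobenius. Then the union of the
groups $G(\sigma^{-m}(\cR)[1/p])$ is dense in $G(W(R^{\perf})[1/p])$.
\end{fact}

The first follows by successive approximation, since $1-\Ad(b)\sigma$ is a
surjective, hence open, endomorphism of $\g\otimes W(k')[1/p]$
(cf.~\cite{Vas06}). The second is \cite[Prop.~5.4.21]{GR03}, applied to the
$p$-henselian ring $\bigcup_m\sigma^{-m}(\cR)$.

The proof of the Approximation Theorem follows an idea from differential
geometry: a path can be made tangent to a bracket-generating distribution by
adding small rapid oscillations (cf.~\cite{Gro86}). When all gaps are at most
$1$, the part of $\g$ with slopes in $[-1,0)$ generates the part with negative
slopes. We use this to deform the generic fiber of $A$ to a small crystal in an
auxiliary variable $x$. We then pull $A$ back by a high power of Frobenius and
substitute $x=t^q$, with $q$ large and prime to $p$. The result nearly satisfies
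the equation of a crystal, and it is nondegenerate enough for Newton's method to
correct it, even at the points where the Newton polygon jumps. Larger gaps are
handled by passing to a Levi subgroup.

\section{A lifting lemma}

After shrinking $X$, choose an \'etale map $t:X\to\mathbb A^1$ with
$t^{-1}(0)=\Sigma$. Let $\cR$ be the formally \'etale lift of $R$ over
$W\langle t\rangle$, with $\varphi(t)=t^p$, and put $\partial=t\,d/dt$. Then
$\partial\varphi=p\varphi\partial$. Every $f\in\cR$ is uniquely of the form
$\sum_{j=0}^{p-1}t^j\varphi(f_j)$, and Dwork's operator is $\psi(f)=f_0$. We
regard $\cR$ as a subring of $W(R^{\perf})$, so that $\varphi=\sigma$ on $\cR$.

Put $\Lambda=\g\otimes\cR$. For $B\in G(\cR[1/p])$ and $w\in t\Lambda[1/p]$,
define operators on $\Lambda[1/p]$ by
\[
\Theta=\Ad(B)\varphi,\qquad \Phi=p\Theta,\qquad
\Psi=p^{-1}\psi\Ad(B)^{-1},\qquad \nabla=\partial+\ad w .
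\]
Thus $\Psi\Phi=1$ and $\Psi(\varphi(f)y)=f\Psi(y)$. Put
\[
E(B,w)=\partial B\cdot B^{-1}+(1-\Phi)w .
\]
A direct computation gives
\begin{equation}\label{commute}
\nabla\Theta y=p\Theta\nabla y+[E(B,w),\Theta y].
\end{equation}
We call the pair $(B,w)$ \emph{horizontal} if $E(B,w)=0$. If moreover
$w\in pt\Lambda$, then $B\varphi$ and $d+w\,dt/t$ define a $G$-crystal on $X$.
If $(B,w)$ is horizontal, then so are $(\varphi(B),p\varphi(w))$ and
$(gB\varphi(g)^{-1},\Ad(g)w-\partial g\cdot g^{-1})$ for $g\in G(\cR[1/p])$.

Call a perfect family $A$ \emph{good} if, for every $N$, after shrinking $X$
there are $m\geq0$ and a horizontal pair $(B,w)$ with
$B\sigma^m(A)^{-1}\equiv1\bmod p^N$. By increasing $m$ we can arrange that
$w\in pt\Lambda$. Then $\sigma^{-m}(B)$ comes from a $G$-crystal on
$\Spec R^{1/p^m}$, so good families are approximable. Goodness is preserved by
$\sigma^{\pm1}$, by $p$-adic limits, and by $\sigma$-conjugation by elements of
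$G(\sigma^{-i}(\cR)[1/p])$. By Facts \ref{open} and \ref{dense}, in proving that
the gap condition implies goodness we may therefore assume that
\begin{equation}\label{finite}
A\in G(\cR[1/p]).
\end{equation}

Say that $B$ has \emph{height} $\leq\beta$ if $p^\beta\Ad(B)^{\pm1}$ are
integral. We fix a basis of $\g$ and apply operators to matrices column by
column.

\begin{lem}\label{newton}
Given $\beta\geq0$ and $l,N\geq1$, there is an integer $n_0$, independent of $X$
and $t$, with the following property. Let $B$ have height $\leq\beta$ and let
$w\in t\Lambda$. Suppose that for some $D\geq1$ and some
$Q\in p^{\beta+1}\End(\g)\otimes\cR$ we have
\begin{equation}\label{nondeg}
\Psi^l(Q)\equiv t^D \bmod p^{\beta+1},
\end{equation}
and that $E(B,w)\in p^{n_0}t^{2D}\Lambda$. Then there is a horizontal pair
$(B',w')$ with $B'B^{-1}\equiv1\bmod p^N$.
\end{lem}

\begin{proof}
Write $E=E(B,w)$. The letter $C$ denotes constants depending only on $\beta$ and
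$l$. We first solve the linearized equation. Let $e\in t^{2D}\Lambda$ and put
\[
v=Q\varphi^l(t^{-D}e),\qquad \eta_1=\sum_{i=0}^{l-1}\Psi^iv,\qquad
r=e-(\Psi-1)\eta_1=e-\Psi^lv+v .
\]
Since $\Psi^iv$ is divisible by $t^{p^{l-i}D}$, we have
$\eta_1\in p^{-C}t^{2D}\Lambda$. Since $\Psi^lv=\Psi^l(Q)t^{-D}e$, condition
(\ref{nondeg}) gives $r\in p^{\beta+1}t^D\Lambda$. Hence
$\Phi r\in pt^{2D}\Lambda$.

The element $y=\Phi(e-r)-(1-\Phi)\eta_1$ lies in $p^{-C}t^{2D}\Lambda$ and is
killed by $\Psi$. So $y=\sum_jt^j\Theta(y_j)$ with $y_j\in p^{-C}\Lambda$, where
$j$ runs over the integers prime to $p$ in $[2D,2D+p)$. For such $j$ the operator
$j+p\nabla$ is invertible on $\Lambda$. Put
\[
a=\sum_jt^j\Theta\bigl((j+p\nabla)^{-1}y_j\bigr),\qquad \eta=e+\eta_1 .
\]
Then $a,\eta\in p^{-C}t^{2D}\Lambda$. By (\ref{commute}) we have
$\nabla a=y+[E,a]$, and therefore
\begin{equation}\label{linear}
\nabla a+(1-\Phi)\eta=e-\Phi r+[E,a].
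\end{equation}

Now suppose that $E\in p^nt^{2D}\Lambda$ with $n$ large, and take $e=-E$. The
construction is $\mathbb Z_p$-linear in $e$, so
$a,\eta\in p^{n-C}t^{2D}\Lambda$ and $\Phi r\in p^{n+1}t^{2D}\Lambda$. For
$g=\exp(a)\in G(\cR)$ we find
\begin{align*}
E(gB,w+\eta)&=\partial g\cdot g^{-1}+\Ad(g)(E-w-\Phi\eta)+w+\eta\\
&\equiv E+\nabla a+(1-\Phi)\eta \mod p^{2n-C}t^{2D}\Lambda .
\end{align*}
By (\ref{linear}), the new error lies in $p^{n+1}t^{2D}\Lambda$. If $n$ is large
in terms of $\beta$ and $l$, then $gB$ still has height $\leq\beta$ and satisfies
(\ref{nondeg}) with the same $Q$, and $w+\eta\in t\Lambda$. We may therefore
repeat this step indefinitely. The corrections tend to zero $p$-adically, and the
limit is the required pair.
\end{proof}

\section{The construction for a constant family}

In this section $\kappa$ is a perfect field of characteristic $p$,
$O=W(\kappa)$, and $A\in G(O[1/p])$ is an element of height $\leq\beta$ whose
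Newton point $\nu$ satisfies
\begin{equation}\label{small}
\langle\alpha,\nu\rangle\leq1\quad\textrm{for all simple roots }\alpha .
\end{equation}
We also fix $N\geq2$. Let $\cP=O[[x]]$, and define $\varphi$, $\psi$, $\partial$,
$\Theta$, $\Psi$ and $E$ as before, with $x$ in place of $t$. We will deform $A$
over $\cP$ so that a condition like (\ref{nondeg}) holds.

In order to substitute for $x$ later, we need series which are rational modulo
each power of $p$. Let $\cA\subset\cP$ be the $p$-adic completion of the local
ring $O[x]_{(p,x)}$. Then $\cA/p=\kappa[x]_{(x)}$ and $\cA[1/p]\cap\cP=\cA$. The
ring $\cA$ is stable under $\varphi$ and $\partial$. It is free over
$\varphi(\cA)$ on $1,x,\ldots,x^{p-1}$, so it is stable under $\psi$. It is also
stable under
\[
I=\lim_{i\to\infty}\partial^{\,(p-1)p^i-1},
\]
which sends $x^j$ to $x^j/j$ if $p\nmid j$ and to $0$ otherwise. The same
operators preserve $O\langle x\rangle\subset\cA$.

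Let $V=\g\otimes O[1/p]$ and $\theta=\Ad(A)\sigma$. The slope decomposition
$V=\bigoplus V_\lambda$ is a grading of the Lie algebra $V$. On $V_\lambda$ the
operator $\theta^i$ multiplies norms by $|p|^{i\lambda}$, up to a factor bounded
independently of $i\in\mathbb Z$. The center of $V$ has slope $0$, so there is a
unique $\delta\in[V,V]$ such that $\ad\delta$ acts by $\lambda$ on $V_\lambda$.
By uniqueness $\theta\delta=\delta$. Put $\n=\bigoplus_{\lambda<0}V_\lambda$.
After extension of scalars this is the nilradical of a parabolic subalgebra, and
it is generated by the Levi submodules containing its negative simple root
spaces. So (\ref{small}) shows that
\begin{equation}\label{generate}
\n\textrm{ is generated as a Lie algebra by }
\bigoplus_{-1\leq\lambda<0}V_\lambda .
\end{equation}

Extend $\theta$ to $V\otimes_O\cP$ as $\Ad(A)\varphi$, and let $\Phi_0$ and
$\Psi_0$ be the operators attached to $A$. Thus $\Phi_0=p\theta$ and
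$\Psi_0(\sum y_jx^j)=\sum\Phi_0^{-1}(y_{pj})x^j$. Choose a homogeneous basis
$v_s\in V_{\lambda_s}$ of the generating space in (\ref{generate}), and distinct
positive integers $j_s$ prime to $p$. Put
\[
\xi^0=\sum_s\sum_{i\geq0}\Phi_0^i(v_sx^{j_s}).
\]
Then $\Psi_0\xi^0=\xi^0$, and the components $\xi^0_\lambda$ with $\lambda>-1$
have entries in $xO\langle x\rangle[1/p]$. Choose a lattice
$\Gamma\subset V_{-1}$ with $\Phi_0\Gamma=\Gamma$ which contains the $v_s$ of
slope $-1$. Let
\[
\Xi=\{\xi\in\xi^0+\Gamma\otimes x\cP:\ \Psi_0\xi=\xi\}.
\]
We give $\Xi$, and every other bounded set of power series, the topology of
coefficientwise convergence.

\begin{lem}\label{model}
After multiplying the $v_s$ and $\Gamma$ by a power of $p$, there are continuous
maps $\xi\mapsto a(\xi),w(\xi)$ from $\Xi$ to
$(\n\otimes x\cP)\cap(p^N\g\otimes\cP)$ such that
\begin{itemize}
\item[(1)] $E(\exp(a(\xi))A,\,w(\xi))=0$;
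\item[(2)] $a(\xi^0)\equiv-\sum_sj_s^{-1}v_sx^{j_s}$ modulo $[\n,\n]\otimes\cP$;
\item[(3)] for each $n$, the $\xi$ for which $a(\xi)$ and $w(\xi)$ are congruent
modulo $p^n$ to elements of $\n\otimes x\cA$ are dense in $\Xi$.
\end{itemize}
\end{lem}

\begin{proof}
With $h=\exp(a)$, the equation in (1) is
$\partial h\cdot h^{-1}+w-\Ad(h)\Phi_0w=0$. Its component of slope $\lambda$ has
the form
\[
\partial a_\lambda+(1-\Phi_0)w_\lambda=e_\lambda ,
\]
where $e_\lambda\in[\n,\n]\otimes x\cP$ is a Lie polynomial in the
$a_{\lambda'}$, $\partial a_{\lambda'}$ and $\Phi_0w_{\lambda'}$ with
$\lambda<\lambda'<0$. We solve it by descending induction on $\lambda$, setting
\[
w_\lambda=\begin{cases}
\xi_\lambda+\sum_{i\geq0}\Phi_0^ie_\lambda&\textrm{if }\lambda>-1,\\
\xi_\lambda-\sum_{i\geq1}\Psi_0^ie_\lambda&\textrm{if }\lambda\leq-1,
\end{cases}
\qquad a_\lambda=I\bigl(e_\lambda-(1-\Phi_0)w_\lambda\bigr).
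\]
For $\lambda\neq-1$ these series of operators converge in norm. The components
with $\lambda>-1$, and hence $e_{-1}$, are independent of $\xi$ and have entries
in $xO\langle x\rangle[1/p]$. So $\Psi_0^ie_{-1}\to0$, and the series for
$\lambda=-1$ converges in the same space. In every case $\Psi_0$ kills
$e_\lambda-(1-\Phi_0)w_\lambda$. This element therefore involves only exponents
prime to $p$, and it equals $\partial a_\lambda$. This proves (1).

The resulting $a$ and $w$ are obtained from $\xi$ by finitely many brackets and
bounded linear operators. They are continuous on $\Xi$, and they become divisible
by $p^N$ after scaling. Modulo $[\n,\n]$ we have
$\partial a\equiv-(1-\Phi_0)\xi$, which gives (2).

The formulas make sense for any $\xi\in\xi^0+\Gamma\otimes x\cP$. They are
Lipschitz for the $p$-adic norm, and they give elements of $\n\otimes x\cA$ when
$\xi_{-1}\in\Gamma\otimes x\cA$. An element of $\Gamma\otimes x\cP$ fixed by
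$\Psi_0$ is freely determined by its coefficients with exponents prime to $p$,
and the same holds modulo $p^n$. By induction on the exponent, (3) is therefore
reduced to the following claim: given $n$, $y\in\Gamma/p^n$ and $j$ prime to $p$,
there is a $\Psi_0$-fixed element of $(\Gamma/p^n)\otimes\cA$ of the form
$yx^j+(\textrm{higher terms})$.

Choose a finite Galois extension $\kappa'/\kappa$ such that
$\Gamma\otimes W_n(\kappa')$ has a basis fixed by $\Phi_0$. For a fixed vector
$v$ and $u\in\kappa'$, the series
\[
\operatorname{Tr}_{\kappa'/\kappa}\Bigl(\frac{v[u]x^j}{1-[u]x^j}\Bigr)
\]
is rational and fixed by $\Psi_0$, and its coefficient of $x^j$ is
$\operatorname{Tr}(v[u])$. The elements $v[u]$ generate
$\Gamma\otimes W_n(\kappa')$ as an abelian group and the trace is surjective, so
the claim follows.
\end{proof}

Next we show that $a(\xi^0)$ is nondegenerate. Let
$\tilde\cP=W(\kappa[[x]]^{\perf})$, with $x$ identified with its Teichm\"uller
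lift. Every $f\in\tilde\cP$ has a unique $p$-adically convergent expansion
\[
f=\sum_{j\in\mathbb Z[1/p]\cap[0,1)}x^jf_j,\qquad f_j\in\cP .
\]
Put $\pr f=f_0$. Likewise, elements of
$\tilde\cF=W(\kappa((x))^{\perf})[1/p]$ have expansions with coefficients in
$\cF$, the fraction field of the $p$-adic completion of $\cP[1/x]$.

Let $a\in(\n\otimes x\cP)\cap(p^N\g\otimes\cP)$, and put $h=\exp(a)$ and $B=hA$.
The operator $\Theta=\Ad(h)\theta$ is bijective on $V\otimes\tilde\cP$. Its
inverse preserves the kernel of $\pr$, and $p\Psi=\pr\Theta^{-1}$ on
$V\otimes\cP$. Hence
\begin{equation}\label{psipr}
(p\Psi)^l(\pr\Theta^ly)=\pr y\qquad(y\in V\otimes\tilde\cP,\ l\geq0).
\end{equation}
Let $\theta$ act on $\exp(\n\otimes\tilde\cP)$ through the Lie algebra. Since
$\theta^{-i}\to0$ on $\n$, the product
\[
H=\theta^{-1}(h)^{-1}\,\theta^{-2}(h)^{-1}\,\theta^{-3}(h)^{-1}\cdots
\]
converges, uniformly in $a$. It satisfies $h\theta(H)=H$, so that
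$\Theta\Ad(H)=\Ad(H)\theta$. Put $\gamma=\Ad(H)\delta$. Then
$\Theta\gamma=\gamma$ and $\gamma-\delta\in\n\otimes\tilde\cP$, and $\ad\gamma$
acts by $\lambda$ on the part of $(V\otimes\tilde\cF,\Theta)$ of slope $\lambda$.

\begin{lem}\label{span}
For $a=a(\xi^0)$, the components $\gamma_j$ with $j\neq0$ span $\n\otimes\cF$.
\end{lem}

\begin{proof}
Let $\h\subset\n\otimes\cF$ be their span. Comparing components in
$\gamma=\sum x^{pj}\Theta(\gamma_j)$ shows that $\h$ is contained in the span of
$\Theta(\h)$. The two spaces have the same dimension, so they are equal. Thus
$\h\otimes\tilde\cF$ is a subisocrystal. It is the sum of its isoclinic parts, so
it is stable under $\ad\gamma$. For $y\in\h$, all components of
$[\gamma,y]=\sum x^j[\gamma_j,y]$ therefore lie in $\h$. This shows that $\h$ is
a Lie subalgebra.

Modulo $[\n,\n]$, the equation $\Theta\gamma=\gamma$ reads
$(1-\theta)(\gamma-\delta)\equiv[a,\delta]$. By Lemma~\ref{model}(2),
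\[
\gamma-\delta\equiv-\sum_{i\geq1}\sum_s\frac{\lambda_s}{j_s}\,
\theta^{-i}(v_s)\,x^{j_s/p^i}.
\]
Fix $i\geq1$ with $p^i>\max j_s$. Each exponent $j_s/p^i$ is then incongruent
modulo $\mathbb Z$ to every other exponent in the sum. So the image of $\h$ in
$(\n/[\n,\n])\otimes\cF$ contains all the $\theta^{-i}(v_s)$, which span that
space by (\ref{generate}). As $\n$ is nilpotent, $\h=\n\otimes\cF$.
\end{proof}

\begin{thm}\label{constant}
There are integers $l,J\geq1$ with the following property. For every $n$ there
are $a,w\in p^N\g\otimes x\cA$ and $Q\in p^{\beta+1}\End(\g)\otimes x\cA$ such
that, for $B=\exp(a)A$,
\[
E(B,w)\equiv0\bmod p^n\qquad\textrm{and}\qquad
\Psi^l(Q)\equiv x^J\bmod p^{\beta+1}.
\]
\end{thm}

\begin{proof}
By Lemma~\ref{span}, choose a set $S$ of nonzero exponents such that for
$a=a(\xi^0)$ the $\gamma_j$ with $j\in S$ form a basis of $\n\otimes\cF$. For
general $a$, let $Z$ be the square matrix whose columns are the vectors
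$x^{1-j}\gamma$ for $j\in S$ and the vectors $\Ad(H)u$ for $u$ in a fixed
homogeneous basis of $\bigoplus_{\lambda\geq0}V_\lambda$. The matrices
$\Theta^lZ$ are bounded uniformly in $l\geq0$ and in $a$. Put $T=\pr Z$ and
$\Delta(a)=\det T$.

The columns of $T$ of the first kind are the $x\gamma_j$. Those of the second
kind are equal to $u$ plus terms of smaller slope. Hence
$\Delta(a(\xi^0))\neq0$. The function $\Delta$ is bounded, continuous, and
uniformly continuous for the $p$-adic norm, because $H$ is a uniform limit of
finite products. If $a\in\n\otimes x\cA$, then $T$ and $\pr\Theta^lZ$ have
entries in $\cA[1/p]$.

Let $\tau$ be the largest integer such that $\Delta(a(\xi))\in p^\tau\cP$ for all
$\xi\in\Xi$. For a suitable $J_0$, the set of $\xi$ for which the reduction of
$p^{-\tau}\Delta(a(\xi))$ in $\kappa[[x]]$ has order exactly $J_0$ is nonempty,
and it is open. Put $J=(\beta+1)J_0+1$.

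Given $n$, Lemma~\ref{model}(3) provides $\xi$ in this open set and
$a,w\in\n\otimes x\cA$ as close as we like to $a(\xi),w(\xi)$ in the $p$-adic
norm. We choose them so close that they are divisible by $p^N$, that
$E(B,w)\equiv0\bmod p^n$, and that $\Delta'=p^{-\tau}\Delta(a)$ is an element of
$\cA$ whose reduction has order $J_0$. Then $x^{J_0}\in(\Delta',p)$, so there is
$f\in x\cA$ with $f\Delta'\equiv x^J\bmod p^{\beta+1}$. Let $T^*$ be the adjugate
of $T$ and put
\[
Q=p^{l-\tau}\,(\pr\Theta^lZ)\,\varphi^l(fT^*).
\]
By (\ref{psipr}), $\Psi^l(Q)=p^{-\tau}fTT^*=f\Delta'$. The matrix $Q$ is divisible
by $x$. By the uniform bounds, it is divisible by $p^{\beta+1}$ as soon as $l$
exceeds a constant which does not depend on $n$.
\end{proof}

\section{The proof for gaps at most one}

We return to the curve $X$. Let $\kappa$ be the perfection of its function field,
so that $\cR\subset O$. For $m\geq1$ put
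\[
q=1+mp^m .
\]
We first explain how to substitute $x=t^q$. Let $\cO_n$ be the direct limit of
the rings $\cR/p^n$ over all shrinkings of $X$. Since $\Sigma$ is the zero set of
$t$, the elements of $1+t\cO_n$ are units and $\cO_n[1/t]$ lifts the function
field of $X$. Hence $O/p^n=\bigcup_i\sigma^{-i}(\cO_n[1/t])$.

Write $f\in\cA/p^n$ as a quotient of polynomials whose denominator has constant
term $1$. Let $f^{(m)}$ be the result of applying $\sigma^m$ to the coefficients
and putting $x=t^q$.

\begin{lem}\label{substitute}
For $m$ large in terms of $f$, the element $f^{(m)}$ is defined and lies in
$\cO_n[1/t]$. If $f$ is divisible by $x$, it lies in $t^{\lceil q/2\rceil}\cO_n$.
Any finite set of identities in $\cA/p^n$ involving the ring operations,
$\varphi$, $\psi$ and $\partial$ is preserved by $f\mapsto f^{(m)}$ for all large
$m$.
\end{lem}

\begin{proof}
If $u\in O/p^n$, then $\sigma^i(u)\in t^{-d}\cO_n$ for some $i$ and $d$. For
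$m\geq i+n$ it follows that $\sigma^m(u)\in t^{-dp^m}\cO_n$ and
$\partial\sigma^m(u)=0$. Since $q/p^m\to\infty$, each monomial $ux^j$ with
$j\geq1$ is sent into $t^{\lceil q/2\rceil}\cO_n$ for large $m$. In particular
denominators become units. This proves the first two assertions and the
compatibility with the ring operations and with $\varphi$.

Compatibility with $\partial$ follows from $\partial\sigma^m(u)=0$ and
$q\equiv1\bmod p^n$. Finally, if $f=\sum_{j<p}x^j\varphi(f_j)$, then
$f^{(m)}=\sum_{j<p}t^{qj}\varphi(f_j^{(m)})$. As $q$ is prime to $p$, this gives
$\psi(f^{(m)})=f_0^{(m)}$.
\end{proof}

\begin{thm}\label{gapone}
A perfect family whose generic Newton point satisfies \textup{(\ref{small})} is
good.
\end{thm}

\begin{proof}
We may assume (\ref{finite}). Let $A$ have height $\leq\beta$, and fix $N\geq2$.
Regard $A$ as an element of $G(O[1/p])$. Take $l$ and $J$ from
Theorem~\ref{constant}, and then $n_0$ from Lemma~\ref{newton}. Choose $r_1$ with
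$p^{r_1}\geq4J$, put $n=n_0+\beta r_1$, and take $a$, $w$, $Q$ from
Theorem~\ref{constant}.

After clearing powers of $p$, the two congruences of Theorem~\ref{constant} are
identities of the kind considered in Lemma~\ref{substitute}, modulo a power of
$p$, in the entries of $p^{-N}a$, $p^{-N}w$, $p^{-\beta-1}Q$ and
$p^\beta\Ad(A)^{\pm1}$. For large $m$ we make the substitution, shrink $X$, and
lift the results to $\cR$. We obtain
\[
a_m,w_m\in p^Nt^{\lceil q/2\rceil}\Lambda,\qquad
Q_m\in p^{\beta+1}\End(\g)\otimes\cR .
\]
Put $g=\exp(a_m)$ and $B=g\varphi^m(A)$, and let $\Phi$ and $\Psi$ now refer to
this $B$. It has height $\leq\beta$, and
\[
\Psi^l(Q_m)\equiv t^{qJ}\bmod p^{\beta+1}.
\]
We have $E(B,w_m)=E_1+E_2$, where
\[
E_1=\partial g\cdot g^{-1}+(1-\Phi)w_m,\qquad
E_2=p^m\Ad(g)\varphi^m(\partial A\cdot A^{-1}).
\]
The first congruence of Theorem~\ref{constant} gives
$E_1\in p^nt^{\lceil q/2\rceil}\Lambda$. Since $\partial A$ is divisible by $t$,
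we have $E_2\in p^{m-C}t^{p^m}\Lambda$, with $C$ depending only on $A$.

It remains to raise the order of vanishing of the error at $\Sigma$. Let $r_2$ be
the least integer with $p^{r_2}\geq2J(m+1)$, and put
\[
w'=w_m-\sum_{i=0}^{r_1-1}\Phi^iE_1-\sum_{i=0}^{r_2-1}\Phi^iE_2 .
\]
Then $E(B,w')=\Phi^{r_1}E_1+\Phi^{r_2}E_2$. Now
$\Phi(t^j\Lambda)\subset p^{-\beta}t^{pj}\Lambda$ and $r_2=O(\log m)$. For large
$m$ it follows that
\[
w'\in t\Lambda\qquad\textrm{and}\qquad E(B,w')\in p^{n_0}t^{2qJ}\Lambda .
\]
Lemma~\ref{newton}, with $D=qJ$, gives a horizontal pair $(B',w'')$ with
$B'B^{-1}\equiv1\bmod p^N$. Since $g\equiv1\bmod p^N$, we have
$B'\varphi^m(A)^{-1}\equiv1\bmod p^N$.
\end{proof}

\section{The proof for arbitrary gaps}

Let $M$ be a standard Levi subgroup of $G$ defined over $\mathbb Z_p$, and let
$\chi$ be the sum of the positive roots not in $M$. For a simple root $\alpha$,
the number $\langle\chi,\alpha^\vee\rangle$ is zero if $\alpha$ is in $M$ and
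positive otherwise. Let $V_\chi$ be the absolutely irreducible representation of
$G$ over $\mathbb Q_p$ with lowest weight $-\chi$. The stabilizer of its lowest
weight line is the opposite parabolic subgroup $P^-=MU^-$. The smallest slope of
a class $c$ on $V_\chi$ is $-\langle\chi,\nu_c\rangle$. If
\begin{equation}\label{mingap}
\min\{\langle\alpha,\nu_c\rangle:\alpha\textrm{ simple and not in }M\}
\end{equation}
is positive, then this slope has multiplicity one, and so is an integer. All
other slopes exceed it by at least (\ref{mingap}).

For a family with generic Newton point $\nu$, we take $M$ to have as simple roots
those $\alpha$ with $\langle\alpha,\nu\rangle\leq1$. By the specialization
theorem, the gap condition at a point $z$ is then equivalent to the equality of
the smallest slopes on $V_\chi$ at $z$ and at the generic point.

The next lemma is the local form of the Drinfeld--Kedlaya theorem
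\cite{Ked00,DK17}. We include the argument, which is short in our notation.

\begin{lem}\label{necessary}
Every $G$-crystal over $k[[t]]$ satisfies the gap condition.
\end{lem}

\begin{proof}
Consider the $F$-isocrystal attached to $V_\chi$. Over $k((t))$ its slope
filtration gives an exact sequence $0\to\cM'\to\cM\to\cM''\to0$, where $\cM'$ has
rank one and $\Hom(\cM'',\cM')$ has slopes less than $-1$. Let $\Theta$ be the
Frobenius on spaces of linear maps, and define $\Phi$, $\Psi$ and $\nabla$ as
before. On $\Hom(\cM'',\cM')$ we have $\Psi^i=p^{-i}\pr\Theta^{-i}\to0$.

Choose a linear section $s$ of the sequence, and put $a=\Theta s-s$ and
$\eta=\nabla s$. Then $\nabla a=(\Phi-1)\eta$. Adding $y$ to $s$ adds
$(p^{-1}-\Psi)y$ to $\Psi a$, so we may assume that $\Psi a=0$. Then
$a=\sum_{0<j<p}t^j\Theta(a_j)$, and
\[
\nabla a=\sum_{0<j<p}t^j\Theta\bigl((j+p\nabla)a_j\bigr)
\]
is also killed by $\Psi$. Hence $(1-\Psi)\eta=0$, so $\eta=0$ and $\nabla a=0$.
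Since $\nabla$ preserves a lattice, $j+p\nabla$ is injective, and $a=0$.

Thus the sequence splits. By de Jong's theorem \cite[Thm.~1.1]{dJ98}, restriction
of $F$-crystals from $k[[t]]$ to $k((t))$ is fully faithful. So $\cM'$ extends to
a direct summand over $k[[t]]$. Having rank one, it has constant slope.
\end{proof}

\begin{lem}\label{levi}
Let $A\in G(\cR[1/p])$ satisfy the gap condition at each point of $\Sigma$. After
shrinking $X$, there is $g\in G(\cR[1/p])$ with $g^{-1}A\varphi(g)=uA_M$, where
$u\in U^-(\cR[1/p])$, and $A_M\in M(\cR[1/p])$ has generic Newton point $\nu$
for~$M$.
\end{lem}

\begin{proof}
We first construct the unit root line, following \cite[\S2]{Kat79}. Let
$F=p^{\langle\chi,\nu\rangle}A\varphi$ act on $V_\chi\otimes\cR[1/p]$. Its
generic slopes are nonnegative, so its iterates are bounded. The images of a
lattice under these iterates therefore generate a finite $\cR$-module. The
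reflexive hull $\cM$ of this module is stable under $F$, and it is projective
because $\cR$ is regular of dimension two.

The slope $0$ has multiplicity one at the generic point and at the points of
$\Sigma$. After shrinking $X$, this holds everywhere. For large $i$, the image of
$F^i$ then spans a line subbundle $\bar\cL$ of $\cM/p$. The operator $F$ induces
an isomorphism $\varphi^*\bar\cL\cong\bar\cL$ and is nilpotent on the quotient.
If two direct summands lifting $\bar\cL$ agree modulo $p^n$, the summands spanned
by their images under $F^i$ therefore agree modulo $p^{n+1}$. Iterating gives an
$F$-stable summand $\cL$ lifting $\bar\cL$.

Over $W(\bar\kappa)[1/p]$, the element $A$ is $\sigma$-conjugate to an element
$b$ of $M$ with Newton cocharacter $\nu$. The line of smallest slope for $b$ is
the lowest weight line. Hence $\cL$ defines an $\cR[1/p]$-point of the closed
orbit $G/P^-\subset\mathbb P(V_\chi)$. The ring $\cR[1/p]$ is a Dedekind domain
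over which $G$ is split. So this point lifts to the full flag variety, first
generically and then everywhere by properness. The obstruction to lifting it
further to $G$ consists of finitely many line bundles. These extend to $\cR$.
After shrinking $X$ they are trivial modulo $p$, and hence trivial. Let $g$ be
such a lift.

Then $g^{-1}A\varphi(g)$ lies in $P^-$; write it as $uA_M$. An element which
$\sigma$-conjugates $uA_M$ to $b$ preserves the lowest weight line, so it lies in
$P^-$. Its image in $M$ then $\sigma$-conjugates $A_M$ to $b$.
\end{proof}

\begin{proof}[Proof of the Approximation Theorem]
Suppose that $A$ is approximable. By Fact~\ref{open}, a sufficiently close
approximation has the same classes as $A$ at the generic point and at $\Sigma$.
The gap condition follows from Lemma~\ref{necessary}.

Conversely, assume the gap condition and (\ref{finite}). By Lemma~\ref{levi} we
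may assume that $A=uA_M$. Theorem~\ref{gapone}, applied to $M$, shows that $A_M$
is good. The automorphism $\theta(y)=A_M\sigma(y)A_M^{-1}$ has negative generic
slopes on the Lie algebra of $U^-$. So the products
\[
H_i=\theta^{-1}(u)^{-1}\cdots\theta^{-i}(u)^{-1}\in U^-(\sigma^{-i}(\cR)[1/p])
\]
converge to an element $H$ with $u\theta(H)=H$, that is, with
$A=HA_M\sigma(H)^{-1}$. Thus $A$ is the limit of the good families
$H_iA_M\sigma(H_i)^{-1}$, and is itself good.
\end{proof}

\section{The proof for a prescribed Hodge type}

We still need perfect families with given classes and Hodge type. These are
supplied by the purity and dimension argument of \cite{Vie13}. The purity theorem
is due to de Jong and Oort \cite{dJO00} and Yang \cite{Yan11}. We prove the case
we need, since our families have no connection.

\begin{lem}\label{purity}
Let $Z=\Spec S$ be an integral affine variety over $k$, and let $F$ be a
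$\sigma$-linear automorphism of $W(S^{\perf})[1/p]^r$. Suppose that the smallest
generic slope is $0$, with multiplicity one. Then the closed set $Z'$ on which
all slopes are positive is empty or of pure codimension one.
\end{lem}

\begin{proof}
We may assume that $Z$ is normal. Let $\Omega$ be an algebraic closure of its
function field and let $v\in W(\Omega)^r$ span the $\mathbb Q_p$-line of vectors
fixed by $F$. Let $\mathcal V\supset S$ be a valuation ring of $\Omega$ of rank
one, with maximal ideal $\mathfrak m$ and center $z\in Z$. We claim that
$z\notin Z'$ if and only if $v\in W(\mathcal V)^r$.

The iterates of $F$ are bounded, so $F^iy\to0$ for every
$y\in W(\mathfrak m)^r$, in the topology of convergence of Witt coordinates. If
$v\in W(\mathcal V)^r$, then $v=F^iv$ shows that $v\notin W(\mathfrak m)^r$.
Hence the slope $0$ occurs at $z$. Conversely, suppose that it occurs, and lift a
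nonzero fixed vector over $\mathcal V/\mathfrak m$ to $y\in W(\mathcal V)^r$.
Then $F^iy$ converges to a nonzero fixed vector over the completion of
$\mathcal V$. This vector is a $\mathbb Q_p$-multiple of $v$, which proves the
claim.

If the lemma fails, we may pass to an affine open subset and assume that $Z'$ is
nonempty and of codimension at least two. The Witt coordinates of $v$ then lie in
every valuation ring above a prime of $S$ of height one. So they are integral
over $S$, and they lie in a valuation ring of rank one centered on $Z'$. This
contradicts the claim.
\end{proof}

We will use three known results. Here $\rho$ is half the sum of the positive
roots, $\defect(c)$ is the defect of $c$, and
$\ell(c)=\langle\rho,\mu-\nu_c\rangle+\frac12\defect(c)$.

\begin{fact}\label{length}
Every maximal chain in $B(G,\mu)$ from $c$ to $[\mu(p)]$ has length $\ell(c)$.
\end{fact}

\begin{fact}\label{cover}
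Let $c'$ be maximal among the classes less than $c$. There is a Galois orbit of
simple roots $\alpha$ with $\langle\alpha,\nu_c\rangle>0$ which has the following
property. If $\chi$ is attached to the Levi subgroup omitting this orbit, then a
class $c''\leq c$ satisfies $c''\leq c'$ if and only if
$\langle\chi,\nu_{c''}\rangle<\langle\chi,\nu_c\rangle$.
\end{fact}

\begin{fact}\label{codim}
For $c\in B(G,\mu)$, the set $c\cap K\mu(p)K$ is stable under multiplication by a
congruence subgroup of $K$ and has codimension $\ell(c)$ in $K\mu(p)K$.
\end{fact}

Fact~\ref{length} is due to Chai, Kottwitz and Hamacher; see
\cite[Thm.~3.4]{Vie20}. For Fact~\ref{cover}, see \cite[Lemma~5]{Vie13} and
\cite[\S2.1]{Ham17}. For Fact~\ref{codim}, \cite[Thms.~A.1 and 2.23]{He16} give
the stability and show that the codimension is
$\langle2\rho,\mu-\nu_c\rangle-\dim X_\mu(c)$, where $X_\mu(c)$ is the affine
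Deligne--Lusztig variety. By \cite[Thm.~3.1]{Zhu17}, this variety has dimension
$\langle\rho,\mu-\nu_c\rangle-\frac12\defect(c)$.

\begin{lem}\label{perfect}
Let $b\in K\mu(p)K$ and $[b]\leq c\in B(G,\mu)$. There is a perfect family on a
smooth connected affine curve which has Hodge type $\mu$ at every point, has
generic class $c$, and has a fiber $\sigma$-conjugate to $b$ under $K$.
\end{lem}

\begin{proof}
If $c=[b]$, take the constant family. Otherwise take $n$ large and let $Y$ be the
smooth connected affine variety with $Y(k)=G(W_n(k))$. Since $G$ is smooth, the
tautological point lifts to $g\in G(W(\cO(Y)^{\perf}))$. Consider the family $gb$
on $Y$. Its fiber at $1$ is $\sigma$-conjugate to $b$ under $K$, by
Fact~\ref{open}.

The map $(k_1,k_2)\mapsto k_1bk_2$ is an orbit map from $K\times K$ onto
$K\mu(p)K$, and $k_1bk_2$ is $\sigma$-conjugate to $\sigma^{-1}(k_2)k_1b$. So by
Fact~\ref{codim} the stratum of a class $c'$ has codimension $\ell(c')$ in $Y$.

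Choose a maximal chain $[\mu(p)]=c^0>c^1>\cdots>c^r=c$. We construct irreducible
closed subsets $Z_i$ of $Y$ containing $1$, of codimension $i$ and with generic
class $c^i$, starting from $Z_0=Y$. By Fact~\ref{cover} and Lemma~\ref{purity},
applied to a twist of $V_\chi$, the locus in $Z_i$ where the class is
$\leq c^{i+1}$ has pure codimension one. It contains $1$; let $Z_{i+1}$ be a
component through $1$. Its generic class $c'\leq c^{i+1}$ satisfies
$\ell(c')\leq i+1$, so $c'=c^{i+1}$ by Fact~\ref{length}.

Finally, choose an irreducible curve in $Z_r$ which passes through $1$ and meets
the stratum of $c$, and pull the family back to its normalization.
\end{proof}

\begin{proof}[Proof of the Converse to Mazur's Inequality in Families]
Conditions (i) and (ii) are necessary by \cite{RR96}, and (iii) is necessary by
Lemma~\ref{necessary}. Suppose that all three hold. Then $c_0\in B(G,\mu)$, so
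$c_0\cap K\mu(p)K$ is nonempty by the converse to Mazur's inequality over a point
\cite{KR03,Lei04,Gas10}. Let $b$ be any element of it.

Let $A$ be the family of Lemma~\ref{perfect}, and let $\Sigma$ consist of the
point with fiber $b$. By (iii) and the Approximation Theorem, for any $N\geq1$
there is a $G$-crystal on a smooth curve whose Frobenius $B$ satisfies
$BA^{-1}\equiv1\bmod p^N$. It has Hodge type $\mu$, since $BA^{-1}$ is integral.
For large $N$, Fact~\ref{open} shows that its generic class is $c$ and that its
fiber over $\Sigma$ is $b$. Completing at this point gives the required
$G$-crystal over $k[[t]]$.
\end{proof}

\begin{proof}[Proof of the Corollary]
Assume (a). After $\sigma$-conjugation under $K$, the given elements have the
form $g_i\mu(p)$ with $g_i\in K$. Add $g_0=1$ to the list, and choose distinct
points $z_i\in\mathbb A^1(k)$. Some translate of the big cell of $G_W$ contains
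all the $g_i$. Interpolating their coordinates by polynomials, we find an open
neighborhood $\Spec R$ of $\Sigma=\{z_i\}$ and $g\in G(W(R^{\perf}))$ with
$g(z_i)=g_i$. The family $g\mu(p)$ has generic Newton point $\mu^\diamond$, since
it has this Newton point at $z_0$. So the gap condition holds everywhere. The
Approximation Theorem and Fact~\ref{open} now give (b), because
$\Spec R^{1/p^m}$ is again an open subset of an affine line.

Statement (b) implies (c), since $B(G,\mu)$ is finite and each of its classes
meets $K\mu(p)K$. Assume (c). The generic class is then $[\mu(p)]$, and some
fiber is basic, with central Newton point $\nu_0$. Write
$\mu^\diamond-\nu_0=\sum r_\alpha\alpha^\vee$ with all $r_\alpha\geq0$. If
$\langle\alpha,\mu^\diamond\rangle>0$, then $r_\alpha>0$, because $\alpha$ pairs
nonpositively with the other simple coroots. By Lemma~\ref{necessary}, this
forces $\langle\alpha,\mu^\diamond\rangle\leq1$.
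\end{proof}

\end{document}
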